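\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Dziobek Configurations with Equal Masses]{Symmetry and Finiteness of Dziobek Configurations with Any Number of Equal Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Dziobek configuration is a central configuration of the Newtonian $n$-body problem that spans a space of dimension $n-2$. We prove that for every $n$, there are only finitely many Dziobek configurations of $n$ equal masses. Each of them consists of at most three mutually orthogonal regular simplices, which extends Albouy's symmetry theorem from four bodies to all $n$. Their number has order of magnitude $3^n$, and $n^2$ if the labels are forgotten. For unequal masses and every $n$, we give explicit relations that the masses must satisfy if finiteness fails. No computer calculations are used.
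\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Central configurations are the positions of $n$ gravitating bodies that collapse homothetically when released from rest. Chazy and Wintner \cite{Win} asked whether given positive masses have only finitely many of them up to similarity, and the planar case is the sixth problem on Smale's list \cite{Sma}. The answer is classical when the bodies span a space of dimension $1$ or $n-1$. Central configurations of dimension $n-2$ are named after Dziobek \cite{Dzi}. They include the non-collinear ones of four bodies in the plane and the non-planar ones of five bodies in space.

Moeckel \cite{Moe} proved that \emph{generic} masses have finitely many Dziobek configurations; see \cite{Dia} for other potentials and \cite{Gen} for the recent planar analogue. Such theorems say nothing about a prescribed choice of masses, such as equal ones. For all positive masses, finiteness of Dziobek configurations is due to Hampton and Moeckel \cite{HM} for $n=4$. For $n=5$ it is due to Liu and Liu \cite{LL}, after Hampton and Jensen \cite{HJ} had confined possible exceptions to an explicit set.

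Equal masses raise a second question, namely whether the configurations are symmetric. Albouy \cite{Alb1} proved this for $n=4$, which led to the classification \cite{Alb2}. For $n=5$, Faug\`ere and Kotsireas \cite{FK} treated the convex case, and a computer-assisted classification is given in \cite{MZ}. For larger $n$ there are symmetry results for special convex shapes \cite{AFS} and finiteness results under an assumed symmetry \cite{Lea}. To our knowledge, both questions were open for general $n$. Our main result answers them.

\begin{theorem*}
Consider $n\geq 3$ bodies of equal mass.
\begin{enumerate}
\item In every Dziobek configuration, the bodies can be divided into two or three sets such that every permutation preserving each set is induced by an isometry.
\item There are only finitely many Dziobek configurations up to similarity.
\item There are absolute constants $C_1,C_2>0$ such that their number lies between $C_13^n$ and $C_23^n$. Up to relabeling, it lies between $C_1n^2$ and $C_2n^2$.
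\end{enumerate}
\end{theorem*}

For unequal masses we do not prove finiteness in all cases, but we make Moeckel's theorem explicit for every $n$. We write $m_P=\sum_{i\in P}m_i$.

\begin{theorem*}
Positive masses $m_1,\dots,m_n$ have finitely many Dziobek configurations up to similarity, unless one of the following holds.
\begin{enumerate}
\item[(a)] There is a decomposition $\{1,\dots,n\}=A\sqcup B\sqcup P_1\sqcup Q_1\sqcup\dots\sqcup P_k\sqcup Q_k$, with $k\geq0$ and all $P_a,Q_a$ nonempty, such that for some choice of signs
\[
m_A-m_B+2\sum_{a=1}^k\pm\sqrt{m_{P_a}m_{Q_a}}=0 .
\]
\item[(b)] There are disjoint nonempty sets $P_1,\dots,P_k$ of bodies with $k\geq1$, cube roots of unity $\omega_{ij}=\omega_{ji}$ and $u\in(\C^\times)^k$ such that
\[
\sum_a m_{P_a}u_a^3=0\quad\text{and}\quad Wu=0,\qquad\text{where } W_{ab}=\sum_{\substack{i\in P_a,\ j\in P_b\\ i\neq j}}m_im_j\omega_{ij}.
\]
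\end{enumerate}
The masses satisfying \textup{(a)} or \textup{(b)} lie in a proper algebraic subset.
\end{theorem*}

The main new ingredient is the proof of symmetry. Dziobek's equations attach a real number to each body. We write their kernel as an average of Cauchy kernels. A linear combination of the equations is then described by one rational function, and we choose this function so that all bodies contribute with the same sign. This removes the dependence on $n$ and leaves an integral inequality in one variable.

To deduce finiteness, we follow a hypothetical curve of complex solutions to infinity, using that the potential is constant along it. This strategy comes from \cite{HM} and \cite{AK}. We exclude the ends of the curve by a lower bound for the potential at a real point. A lower bound for the energy is used for the same purpose by Tomar \cite{Tom} in the planar six-body problem.

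\subsection{Outline}
Section~\ref{sec:prelim} recalls Dziobek's equations and introduces the complex variety they define. In Section~\ref{sec:sym} we prove the integral inequality and the symmetry statement. Section~\ref{sec:fin} contains the proof of finiteness and the count. Unequal masses are treated in Section~\ref{sec:unequal}. We close with the simplest configurations and the case of five bodies in Section~\ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dziobek's Equations}
Let $n\geq3$, and let $q_1,\dots,q_n$ be distinct points of a Euclidean space with masses $m_i>0$ and center of mass $0$. We put $r_{ij}=|q_i-q_j|$.

\begin{definition}
The configuration is \emph{central} if there is $\lambda>0$ such that
\[
\sum_{j\neq i}m_jr_{ij}^{-3}(q_i-q_j)=\lambda q_i\qquad\text{for all } i.
\]
It is \emph{normalized} if $\lambda=\sum_i m_i$. A central configuration whose affine span has dimension $n-2$ is a \emph{Dziobek configuration}.
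\end{definition}

Every central configuration has a unique normalized rescaling. The normalized equations read
\begin{equation}\label{eq:cc}
\sum_{j\neq i}m_j(r_{ij}^{-3}-1)(q_i-q_j)=0 .
\end{equation}
The next lemma is classical \cite{Dzi,Moe}. We include the proof in order to fix the signs.

\begin{lemma}\label{lem:dziobek}
For a normalized Dziobek configuration there are $x\in\R^n\setminus\{0\}$, unique up to sign, and $c\in\R$ such that $\sum_i m_ix_iq_i=0$ and
\begin{align}
\sum_i m_ix_i&=0,\label{eq:D1}\\
r_{ij}^3(1-x_ix_j)&=1\qquad\text{for all } i\neq j,\label{eq:D2}\\
\sum_{j\neq i}m_jx_jr_{ij}^2&=c\qquad\text{for all } i.\label{eq:D3}
\end{align}
\end{lemma}

\begin{proof}
The vectors $k\in\R^n$ with $\sum k_i=0$ and $\sum k_iq_i=0$ form a line. Fix a generator $k$. Consider the symmetric matrix with off-diagonal entries $m_im_j(1-r_{ij}^{-3})$ and row sums zero. By \eqref{eq:cc} its rows lie on this line, so it equals $\tau kk^T$ for some $\tau\in\R$.

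The sum $\sum_jk_jr_{ij}^2=\sum_jk_j|q_j|^2$ does not depend on $i$. Hence $\sum_{i<j}k_ik_jr_{ij}^2=0$, and
\[
\sum_{i<j}k_ik_j(r_{ij}^2-1)=\tfrac12\sum_ik_i^2>0 .
\]
For some pair, $k_ik_j$ is therefore nonzero and has the sign of $1-r_{ij}^{-3}$. Thus $\tau>0$, and we take $x_i=\sqrt\tau\,k_i/m_i$.
\end{proof}

\subsection{The Complex Variety}
Let $\D$ be the complex affine variety defined by \eqref{eq:D1}--\eqref{eq:D3} in the variables $x_i$, $r_{ij}=r_{ji}$ and $c$. We call a point of $\D$ \emph{positive} if it is real and all $r_{ij}>0$. We will use the functions
\[
U_i=\sum_{j\neq i}\frac{m_im_j}{r_{ij}},\qquad I_i=\sum_{j\neq i}m_im_jr_{ij}^2,\qquad U=\frac12\sum_iU_i,\qquad I=\frac12\sum_iI_i .
\]

\begin{lemma}\label{lem:energy}
On $\D$ we have
\begin{equation}\label{eq:virial}
I_i-U_i=c\,m_ix_i
\end{equation}
and $U=I$. The function $U$ is constant on every irreducible curve in $\D$. If the curve contains a positive point, this constant is real and at least $\sum_{i<j}m_im_j$.
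\end{lemma}

\begin{proof}
By \eqref{eq:D2} we have $x_ix_jr_{ij}^2=r_{ij}^2-r_{ij}^{-1}$. Multiplying \eqref{eq:D3} by $m_ix_i$ gives \eqref{eq:virial}, and summing over $i$ gives $U=I$. Along a curve we have $d(r_{ij}^{-1})=-\frac13r_{ij}^2\,d(x_ix_j)$, so that
\[
dU=-\frac13\sum_im_i\,dx_i\sum_{j\neq i}m_jx_jr_{ij}^2=-\frac c3\,d\Big(\sum_im_ix_i\Big)=0 .
\]
Finally, $2r^{-1}+r^2\geq3$ for $r>0$. At a positive point this gives $3U=2U+I\geq3\sum_{i<j}m_im_j$.
\end{proof}

\begin{remark}\label{rem:pole}
We regard the coordinates on an irreducible curve in $\D$ as meromorphic functions on its smooth compact model. A given $x$ belongs to only finitely many points of $\D$. So some $x_i$ is nonconstant on the curve and has a pole. Limits and the symbols $O$, $o$, $\sim$ will refer to the approach to a chosen point of the compact model.
\end{remark}

\subsection{The Kernel}
For $\tau<1$ we put $R(\tau)=(1-\tau)^{-2/3}$, so that $r_{ij}^2=R(x_ix_j)$ at a positive point. Consider the probability measure
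\[
d\nu(s)=\kappa\, s^{-1/3}(1-s)^{-2/3}\,ds,\qquad \kappa=\frac{\sqrt3}{2\pi},
\]
on $(0,1)$. By Euler's beta integral, its moments are the Taylor coefficients of $R$ at $0$. By analytic continuation,
\begin{equation}\label{eq:stieltjes}
R(\tau)=\int\frac{d\nu(s)}{1-s\tau}\qquad\text{for all }\tau<1 .
\end{equation}

\section{Symmetry for Equal Masses}\label{sec:sym}

\subsection{An Integral Inequality}
For $a>0$ we define
\[
\beta_a(y)=\begin{cases}\dfrac{a-y}{1-ay}&\text{if } a<1,\\[2mm] 1&\text{if } a\geq1.\end{cases}
\]
The two formulas agree for $a=1$.

\begin{lemma}\label{lem:ineq}
Let $a>0$, and let $\chi$ be a positive, continuous, nondecreasing function on $[0,\max(1,a)]$. Put $\theta(y)=\beta_a(y)\chi(y)/(1+y)^2$. Then
\begin{equation}\label{eq:ineq}
a^2\int s\,\theta(sa)\,d\nu(s)>\frac12\int\theta(\sqrt s)\,d\nu(s).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Reduction to $a\leq1$.} For $a\geq1$ we have $a/(1+sa)\geq1/(1+s)$ and $\chi(sa)\geq\chi(s)$. Hence $a^2\theta(sa)\geq\theta(s)$, and \eqref{eq:ineq} follows from the case $a=1$. From now on, let $a\leq1$.

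\emph{Reduction to $\chi=1$.} We substitute $y=sa$ on the left and $y=\sqrt s$ on the right. The difference of the two sides becomes $\kappa\int_0^1\theta(y)E(y)\,dy$, where
\[
E(y)=a\,y^{2/3}(a-y)^{-2/3}\,\mathbf 1_{\{y<a\}}-y^{1/3}(1-y^2)^{-2/3}.
\]
On $(0,a)$, the cube of the ratio of these two terms is $a^3y(1-y^2)^2/(a-y)^2$. Its logarithmic derivative is
\[
\frac1y-\frac{4y}{1-y^2}+\frac2{a-y}\ \geq\ \frac1y-\frac{4y}{1-y^2}+\frac2{1-y}\ =\ \frac1y+\frac2{1+y}\ >\ 0 .
\]
So it increases from $0$ to $\infty$ if $a<1$, and from $0$ to $4$ if $a=1$. Hence there is $y_0\in(0,a)$ with $E<0$ on $(0,y_0)$ and $E>0$ on $(y_0,a)$. On $(a,1)$, both $E$ and $\beta_a$ are negative. Thus $\beta_aE\leq0$ to the left of $y_0$ and $\beta_aE\geq0$ to the right of it. Since $\chi$ is nondecreasing,
\[
\int_0^1\theta E\,dy\ \geq\ \chi(y_0)\int_0^1\frac{\beta_aE}{(1+y)^2}\,dy .
\]
It is therefore enough to treat $\chi=1$.

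\emph{Reduction to $a=1$.} Write $t=\sqrt s$. We have to show that $\int F_a\,d\nu>0$, where
\[
F_a=\frac{a^2t^2\beta_a(at^2)}{(1+at^2)^2}-\frac{\beta_a(t)}{2(1+t)^2}.
\]
We claim that $F_a\geq F_1$ for $0<t<1$. Put $N=1+2at+at^2$. The identities
\begin{gather*}
1-\beta_a(y)=\frac{(1-a)(1+y)}{1-ay},\\
(1+at)(1+at^2)-2a^2t^2(1+t)=(1-at)N
\end{gather*}
give
\[
F_a=\frac{a^2t^2}{(1+at^2)^2}-\frac1{2(1+t)^2}+\frac{(1-a)N}{2(1+t)(1+at)(1+at^2)} .
\]
Using $1+a+2at^2=N+a(1-t)^2$, we obtain
\[
F_a-F_1=(1-a)\left(\frac{N}{2(1+t)(1+at)(1+at^2)}-\frac{t^2\big(N+a(1-t)^2\big)}{(1+at^2)^2(1+t^2)^2}\right).
\]
Now $2(1+at^2)-(1+t)(1+at)=(1-t)(1-at)\geq0$. So the first fraction is at least $N/\big(4(1+at^2)^2\big)$, and
\[
F_a-F_1\ \geq\ \frac{(1-a)(1-t)^2\big(N(1+t)^2-4at^2\big)}{4(1+at^2)^2(1+t^2)^2}.
\]
This is nonnegative because $N\geq1$ and $(1+t)^2\geq4t\geq4at^2$. The claim follows.

\emph{The case $a=1$.} Since $(1+\sqrt s)^2\geq1+3s$, formula \eqref{eq:stieltjes} and its derivative give
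\begin{align*}
\int F_1\,d\nu&\geq\int\left(\frac{s}{(1+s)^2}-\frac1{2(1+3s)}\right)d\nu\\
&=R'(-1)-\frac12R(-3)=2^{-7/3}\left(\frac{2^{5/3}}3-1\right).
\end{align*}
This is positive because $32>27$.
\end{proof}

\subsection{At Most Three Values}
In the rest of this section and in Section~\ref{sec:fin}, all masses are equal to $1$.

\begin{theorem}\label{thm:three}
At a positive point of $\D$, the numbers $x_1,\dots,x_n$ take at most three distinct values.
\end{theorem}

\begin{proof}
Suppose not. Choose four bodies with values $b<u<v<a$, where $a=\max_ix_i$ and $b=\min_ix_i$. By \eqref{eq:D1} we have $b<0<a$. By \eqref{eq:D2} we have $x_ix_j<1$ for $i\neq j$. In particular $ua$, $va$, $ub$ and $vb$ are less than $1$, which forces $|u|,|v|<1$. It follows that $1-uy$ and $1-vy$ are positive on $[b,a]\cup[-1,1]$.

Consider the rational function
\[
\Theta(y)=\frac{\beta_a(y)\,\beta_{-b}(-y)}{(1-uy)(1-vy)}.
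\]
It is regular on $[b,a]\cup[-1,1]$ and nonnegative on $[b,a]$.

\emph{An identity.} Let $J$ be the set of those of the four chosen bodies for which $|x_i|<1$. Then $y\Theta(y)\prod_{i\in J}(1-x_iy)$ is a polynomial of degree $|J|-1$. The $x_i$ with $i\in J$ are distinct, so the polynomials $\prod_{j\in J\setminus\{i\}}(1-x_jy)$ form a basis of the polynomials of degree less than $|J|$. Indeed, reversing their coefficients gives the Lagrange basis up to scalars. Hence there are real numbers $\lambda_i$ with
\[
y\,\Theta(y)=\sum_{i\in J}\frac{\lambda_i}{1-x_iy}.
\]
Setting $y=0$ shows that $\sum_{i\in J}\lambda_i=0$.

We multiply the $i$-th equation \eqref{eq:D3} by $\lambda_i$ and sum over $J$. The constant $c$ drops out. Since $x_i^2<1$ for $i\in J$, we may add the diagonal terms on both sides, and we get
\[
\sum_{l=1}^nx_l\sum_{i\in J}\lambda_iR(x_ix_l)=\sum_{i\in J}\lambda_ix_iR(x_i^2).
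\]
We insert \eqref{eq:stieltjes}, and on the right we use
\[
\frac{x}{1-sx^2}=\frac1{2\sqrt s}\left(\frac1{1-x\sqrt s}-\frac1{1+x\sqrt s}\right).
\]
The result is
\begin{equation}\label{eq:identity}
\sum_{l=1}^nx_l^2\int s\,\Theta(sx_l)\,d\nu=\frac12\int\Theta(\sqrt s)\,d\nu+\frac12\int\Theta(-\sqrt s)\,d\nu .
\end{equation}
Every summand on the left is nonnegative, since $sx_l\in[b,a]$.

\emph{The two extreme bodies.} On $[0,\max(1,a)]$ we have $\Theta(y)=\beta_a(y)\chi(y)/(1+y)^2$ with
\[
\chi(y)=\beta_{-b}(-y)\cdot\frac{1+y}{1-uy}\cdot\frac{1+y}{1-vy}.
\]
The first factor is $1$ if $|b|\geq1$, and it is $(|b|+y)/(1+|b|y)$ if $|b|<1$. In both cases it is positive and nondecreasing. The other two factors are positive, and they are increasing because $u,v>-1$. Lemma~\ref{lem:ineq} therefore gives
\[
a^2\int s\,\Theta(sa)\,d\nu>\frac12\int\Theta(\sqrt s)\,d\nu .
\]
Replacing $x$ by $-x$ replaces $a$ by $-b$ and $\Theta(y)$ by $\Theta(-y)$. So the same argument gives
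\[
b^2\int s\,\Theta(sb)\,d\nu>\frac12\int\Theta(-\sqrt s)\,d\nu .
\]
Thus two of the summands on the left of \eqref{eq:identity} already add up to more than the right side. This is a contradiction.
\end{proof}

Part (1) of the main theorem follows, in a more precise form.

\begin{corollary}\label{cor:sym}
In a Dziobek configuration of equal masses, the level sets of $x$ divide the bodies into two or three sets. Every permutation preserving each set is induced by an isometry. The sets are the vertex sets of regular simplices in mutually orthogonal affine subspaces. Their centers lie on a line orthogonal to these subspaces, or they all coincide.
\end{corollary}

\begin{proof}
There are at least two level sets, because $x\neq0$ and $\sum x_i=0$. There are at most three by Theorem~\ref{thm:three}.

If $x_i=x_j$, then $r_{il}=r_{jl}$ for all $l\neq i,j$ by \eqref{eq:D2}. The reflection in the perpendicular bisector of $q_i$ and $q_j$ therefore exchanges these two bodies and fixes all others. It also fixes the center of each set. This gives the isometries, the regularity and the orthogonality. Finally, $\sum x_iq_i=0$ is a nontrivial affine relation between the two or three centers.
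\end{proof}

\section{Finiteness for Equal Masses}\label{sec:fin}

\subsection{Positive Points Are Isolated}
Let $\Pi$ be a partition of the bodies into two or three nonempty blocks, of sizes $n_a$. Let $\D_\Pi\subseteq\D$ be the subvariety on which $x_i$ depends only on the block of $i$, and $r_{ij}$ only on the blocks of $i$ and $j$. We denote these values by $y_a$ and $\rho_{ab}$. The variable $\rho_{aa}$ exists only if $n_a\geq2$, and statements about it are to be omitted otherwise. By Corollary~\ref{cor:sym}, every normalized Dziobek configuration gives a positive point of some $\D_\Pi$.

\begin{theorem}\label{thm:isolated}
Every positive point of $\D_\Pi$ is isolated in the complex variety $\D_\Pi$.
\end{theorem}

\begin{proof}
Otherwise the point lies on an irreducible curve in $\D_\Pi$. By Lemma~\ref{lem:energy}, on this curve
\begin{equation}\label{eq:lower}
U=I=\text{const}\geq\binom n2 .
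\end{equation}
By Remark~\ref{rem:pole} there is a point at which some $y_a$ has a pole. We number the blocks so that $y_1$ has a pole of maximal order there. Call the block $a$ \emph{large} if $y_a/y_1$ has a nonzero limit. Since $\sum n_ay_a=0$, at least two blocks are large.

If $a$ and $b$ are large, then $|\rho_{ab}|\sim|y_ay_b|^{-1/3}\to0$ by \eqref{eq:D2}. If all blocks were large, we would get $I\to0$, contrary to \eqref{eq:lower}. So there are three blocks, and after renumbering
\[
y_2/y_1\to-n_1/n_2,\qquad y_3/y_1\to0,\qquad \rho_{11},\rho_{12},\rho_{22}\to0 .
\]

We first show that $c\to0$. The products $y_1y_3$ and $y_2y_3$ cannot both tend to $1$. Choose $a\in\{1,2\}$ such that $y_ay_3$ does not. If $y_ay_3$ is bounded, then $y_3\to0$ and $\rho_{a3}$ is bounded. If it is unbounded, then $|y_3\rho_{a3}^2|\sim|y_3|^{1/3}|y_a|^{-2/3}$. In both cases $y_3\rho_{a3}^2\to0$. The remaining terms of \eqref{eq:D3} for a body in block $a$ are $O(|y_1|^{-1/3})$, so $c\to0$.

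For a body in the third block, \eqref{eq:D3} now gives
\begin{equation}\label{eq:third}
n_1y_1\rho_{13}^2+n_2y_2\rho_{23}^2+(n_3-1)y_3\rho_{33}^2\to0 .
\end{equation}

\emph{Case 1: $y_1y_3\to\infty$.} Then $\rho_{13},\rho_{23}\to0$, so $I=\binom{n_3}2\rho_{33}^2+o(1)$. By \eqref{eq:lower}, we have $n_3\geq2$, and $\rho_{33}$ has a finite nonzero limit. Hence $y_3$ is bounded, and so is the third term of \eqref{eq:third}. On the other hand,
\[
|y_1\rho_{13}^2|\sim|y_1|^{1/3}|y_3|^{-2/3}\to\infty .
\]
So the ratio of the first two terms of \eqref{eq:third} tends to $-1$. The cube of this ratio is asymptotic to $n_1^3y_1/(n_2^3y_2)$, which tends to $-n_1^2/n_2^2$. Therefore $n_1=n_2$.

Now the absolute values of $\rho_{11}^{-1}$, $\rho_{12}^{-1}$ and $\rho_{22}^{-1}$ are all asymptotic to $|y_1|^{2/3}$, while the other terms of $U$ are $O(|y_1|^{1/3})$. There are $n_1^2$ pairs between the first two blocks, and $n_1(n_1-1)$ pairs inside them. Thus
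\[
|U|\geq\big(n_1-o(1)\big)|y_1|^{2/3}\to\infty ,
\]
contrary to \eqref{eq:lower}.

\emph{Case 2: $y_1y_3$ is bounded.} Then $y_3\to0$ and $|\rho_{33}|\to1$. For $a=1,2$, let $f_a$ be the limit of $1-y_ay_3=\rho_{a3}^{-3}$. Since $(n_1y_1+n_2y_2)y_3=-n_3y_3^2\to0$, we have
\begin{equation}\label{eq:mean}
n_1f_1+n_2f_2=n_1+n_2 .
\end{equation}
In particular, one of $\rho_{13}$ and $\rho_{23}$ has a finite nonzero limit. Dividing \eqref{eq:third} by $n_1y_1$ gives $\rho_{13}^2-(1+o(1))\rho_{23}^2\to0$. So $\rho_{13}^2$ and $\rho_{23}^2$ have the same limit, and $|f_1|=|f_2|$. By \eqref{eq:mean} this common value is at least $1$. The limits of $|\rho_{13}|$ and $|\rho_{23}|$ are therefore at most $1$, and
\[
|I|\leq n_3(n_1+n_2)+\binom{n_3}2<\binom n2 .
\]
This again contradicts \eqref{eq:lower}.
\end{proof}

\begin{corollary}\label{cor:upper}
Up to similarity, $n$ equal masses have at most $9\cdot5^6\cdot3^n$ Dziobek configurations. Up to similarity and relabeling, they have at most $9\cdot 5^6\cdot n^2$.
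\end{corollary}

\begin{proof}
After eliminating $c$, the variety $\D_\Pi$ is defined by one linear equation, at most six equations of degree $5$, and at most two equations of degree $3$. By B\'ezout's theorem it has at most $9\cdot5^6$ isolated points. A configuration is determined up to isometry by its mutual distances. There are at most $3^n$ partitions $\Pi$, and at most $n^2$ up to relabeling.
\end{proof}

\subsection{The Lower Bound}

\begin{theorem}\label{thm:lower}
There is $\delta>0$ with the following property. If $n>1/\delta$ and $\Pi$ has three blocks with $|n_a/n-1/3|<\delta$, then there is a Dziobek configuration of equal masses for which $\Pi$ is the partition into level sets of $x$.
\end{theorem}

\begin{proof}
Put $\varepsilon=1/n$ and $\pi_a=n_a/n$. We look for a solution with $x_i=\sqrt\varepsilon\,z_a$ on block $a$, where $z_1,z_2,z_3$ are distinct real numbers. Write $\mu_k=\sum_a\pi_az_a^k$. Equation \eqref{eq:D1} says that $\mu_1=0$. Given this, \eqref{eq:D3} says that
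\begin{align*}
G(z)&=\varepsilon^{-1}\sum_b\pi_bz_b\big(R(\varepsilon zz_b)-1\big)-zR(\varepsilon z^2)\\
&=\Big(\frac23\mu_2-1\Big)z+\varepsilon\Big(\frac59\mu_3z^2-\frac23z^3\Big)+O(\varepsilon^2)
\end{align*}
takes the same value at $z_1$, $z_2$ and $z_3$. In terms of divided differences, we have to solve
\[
\mu_1=0,\qquad G[z_1,z_3]=0,\qquad\varepsilon^{-1}G[z_1,z_2,z_3]=0 .
\]
These equations are analytic in $(z,\pi,\varepsilon)$ near $\varepsilon=0$, where they become
\[
\mu_1=0,\qquad\frac23\mu_2-1=0,\qquad\frac59\mu_3-\frac23(z_1+z_2+z_3)=0 .
\]
For $\pi=(\frac13,\frac13,\frac13)$ they have the solution $z=(-\frac32,0,\frac32)$. Their gradients with respect to $z$ at this point are
\[
\tfrac13(1,1,1),\qquad \tfrac23(-1,0,1),\qquad \tfrac54(1,0,1)-\tfrac23(1,1,1),
\]
and these are linearly independent. For small $\delta$, the implicit function theorem gives a nearby real solution. Hence we get a positive point of $\D_\Pi$ with three distinct values and $x_i=O(\sqrt\varepsilon)$.

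It remains to realize the $r_{ij}$ as distances. On the hyperplane $H=\{\eta\in\R^n:\sum\eta_i=0\}$ we have
\[
\sum_{i\neq j}r_{ij}^2\eta_i\eta_j=-|\eta|^2+\frac23(\eta\cdot x)^2+O(\varepsilon)|\eta|^2,
\]
because $r_{ij}^2=1+\frac23x_ix_j+O(\varepsilon^2)$. For small $\delta$, this quadratic form is negative definite on $H\cap x^\perp$. By \eqref{eq:D3}, the vector $x\in H$ lies in its radical. So the form is negative semidefinite of rank $n-2$ on $H$.

By Schoenberg's criterion \cite{Sch}, this is exactly the condition for the $r_{ij}$ to be the distances of points $q_i$ that span a space of dimension $n-2$. The form then equals $-2|\sum\eta_iq_i|^2$, so $\sum x_iq_i=0$. Finally,
\[
\sum_{j\neq i}(r_{ij}^{-3}-1)(q_i-q_j)=-x_i\sum_jx_j(q_i-q_j)=0,
\]
which is \eqref{eq:cc}.
\end{proof}

\begin{proof}[Proof of the main theorem]
Part (1) is Corollary~\ref{cor:sym}. Part (2) and the upper bounds in (3) are Corollary~\ref{cor:upper}.

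A configuration determines $x$ up to sign, so different partitions in Theorem~\ref{thm:lower} give different configurations. By the law of large numbers, there are $(\frac16-o(1))3^n$ admissible partitions. For large $n$, the number of their triples of block sizes is at least a fixed positive multiple of $n^2$. This proves the lower bounds for large $n$. For each of the remaining $n$ there is at least one Dziobek configuration, as shown in Section~\ref{sec:example}, and we decrease $C_1$ accordingly.
\end{proof}

\section{Unequal Masses}\label{sec:unequal}

In this section the masses are arbitrary positive numbers. If they have infinitely many Dziobek configurations, then $\D$ contains an irreducible curve. The second theorem of the introduction thus follows from the next two statements.

\begin{theorem}
If $\D$ contains an irreducible curve, then the masses satisfy \textup{(a)} or \textup{(b)}.
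\end{theorem}

\begin{proof}
Fix a point of the compact model of the curve. Among the bodies for which $x_i$ is not identically zero, call $i$ and $j$ equivalent if $x_i/x_j\to1$. For a class $P$, let $P^*$ be the set of $j$ with $x_ix_j\to1$ for $i\in P$. It is either empty or a class with $P^{**}=P$. For $i\in P$ and $j\neq i$, the function $r_{ij}$ is unbounded exactly when $j\in P^*$.

Write $k_P=\sum_{i\in P}m_ix_i$ and $U_P=\sum_{i\in P}U_i$. If $P^*\neq P$, the unbounded terms in $\sum_{i\in P}I_i-\sum_{i\in P^*}I_i$ cancel in pairs. So \eqref{eq:virial} gives
\begin{equation}\label{eq:class}
c\,(k_P-k_{P^*})=U_{P^*}-U_P+O(1).
\end{equation}

\emph{Poles of $x$.} Consider any point at which some $x_i$ has a pole, and suppose that $x_1$ has a pole of maximal order there. Let $P_1,\dots,P_k$ be the classes on which $x_i/x_1$ has a nonzero limit $\xi_a$. For $j\in P_a^*$ we have $x_j=O(1/x_1)$, so $U_{P_a^*}=O(1)$. Moreover $U_{P_a}=O(|x_1|^{2/3})$ and $k_{P_a}-k_{P_a^*}\sim m_{P_a}\xi_ax_1$. Hence $c\to0$ by \eqref{eq:class}.

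Such a point exists by Remark~\ref{rem:pole}. So either $c$ vanishes identically, or it is nonconstant and has a pole, at which all $x_i$ are bounded.

\emph{The case where $c$ has a pole.} At this pole all $U_i$ are bounded. If some $x_i$ tended to $0$, then all $r_{ij}$ with this $i$ would be bounded, and $c$ would be bounded by \eqref{eq:D3}. So all $x_i$ have nonzero limits.

Let $A$ and $B$ be the sets of bodies with limit $1$ and $-1$. For a class $P$ with limit $\xi\neq\pm1$, equation \eqref{eq:class} forces $m_P\xi=m_{P^*}/\xi$. Thus $P^*$ is nonempty, and both sides are equal to the same square root of $m_Pm_{P^*}$. The limit of \eqref{eq:D1} is now relation (a).

\emph{The case $c=0$.} We return to a pole of $x$. By \eqref{eq:class}, each $U_{P_a}$ is bounded. Choose $u_a$ with $u_a^3=\xi_a$. Along a sequence approaching the pole, choose $w$ with $w^3=-x_1^2$. After passing to a subsequence, \eqref{eq:D2} gives cube roots of unity $\omega_{ij}$ such that
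\[
\frac1{w\,r_{ij}}\to\omega_{ij}u_au_b\qquad\text{for } i\in P_a,\ j\in P_b,\ i\neq j .
\]
If $j$ lies in none of the $P_b$, the limit is $0$. Therefore $0=\lim U_{P_a}/w=u_a(Wu)_a$. Dividing \eqref{eq:D1} by $x_1$ gives $\sum_am_{P_a}u_a^3=0$. This is (b).
\end{proof}

\begin{lemma}
The positive masses satisfying \textup{(a)} or \textup{(b)} lie in a proper algebraic subset.
\end{lemma}

\begin{proof}
There are finitely many choices of sets and roots of unity, so we may fix one. In (a), the product of the left side over all choices of signs is a polynomial in the masses. It is clearly nonzero if $k=0$. If $k\geq1$, it is nonzero when $m_{P_1}$ and $m_{Q_1}$ are much larger than the other masses.

For (b) we reduce modulo the prime above $3$ in $\mathbb Z[e^{2\pi i/3}]$, where every $\omega_{ij}$ becomes $1$. Put $\sigma_a=\sum_{i\in P_a}m_i^2$. Then $W_{ab}$ reduces to $m_{P_a}m_{P_b}-\delta_{ab}\sigma_a$, so $\det W$ reduces to
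\[
\pm\Big(\prod_a\sigma_a-\sum_am_{P_a}^2\prod_{b\neq a}\sigma_b\Big)\in\mathbb F_3[m_1,\dots,m_n].
\]
Suppose that some $P_a$ has at least two elements. Then $\sigma_a$ does not divide $m_{P_a}^2$, and it is coprime to the other $\sigma_b$. So it does not divide the displayed polynomial. Hence $\det W$ is a nonzero polynomial, and (b) forces it to vanish.

Suppose now that all $P_a$ are singletons, say $P_a=\{a\}$. Then $v=(m_au_a)_a$ lies in the kernel of the matrix with zero diagonal and off-diagonal entries $\omega_{ab}$. This matrix reduces to the all-ones matrix minus the identity, which has rank at least $k-1$. So $v$ is determined up to a scalar, independently of the masses. The relation $\sum_av_a^3/m_a^2=0$ is then a nontrivial condition on the masses.
\end{proof}

\begin{remark}
An even number of equal masses satisfies (a) with $k=0$. So the main theorem does not follow from this criterion.
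\end{remark}

\section{Example: Two Simplices and Five Bodies}\label{sec:example}

We return to equal masses and first consider two blocks, of sizes $p$ and $q$ with $p+q=n\geq3$. By \eqref{eq:D1}, the values of $x$ are $q\sqrt\tau$ and $-p\sqrt\tau$ for some $\tau>0$, up to a common sign. Equation \eqref{eq:D3} becomes
\[
\frac{p-1}{2p}R(q^2\tau)+\frac{q-1}{2q}R(p^2\tau)=R(-pq\tau),
\]
where a term with coefficient zero is omitted. As $\tau$ grows from $0$, the left side increases from a value less than $1$ to infinity, and the right side decreases from $1$. So there is exactly one solution.

The two terms on the left are the squared circumradii of regular simplices with $p$ and $q$ vertices and squared edge lengths $R(q^2\tau)$ and $R(p^2\tau)$. Placing these simplices in orthogonal subspaces with a common center therefore realizes all the distances $r_{ij}$. We have $\sum x_iq_i=0$, so \eqref{eq:cc} holds as in the proof of Theorem~\ref{thm:lower}. Thus each partition into two blocks gives exactly one Dziobek configuration.

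For $n=4$ these are the square and the equilateral triangle with a body at its center. The only other partition type is $(2,1,1)$, and we recover the axis of symmetry found in \cite{Alb1}.

For $n=5$, the types $(4,1)$ and $(3,2)$ give the regular tetrahedron with a body at its center and the triangular bipyramid. In type $(3,1,1)$, three bodies form an equilateral triangle and the other two lie on its axis. In type $(2,2,1)$, the configuration has two perpendicular planes of symmetry. By Corollary~\ref{cor:sym}, every non-planar central configuration of five equal masses in $\R^3$, convex or not, has one of these four forms.

\end{document}
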